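\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,times}

\def\a{{\bf a}} \def\b{{\bf b}} \def\e{{\bf e}} \def\f{{\bf f}} \def\g{{\bf g}}
\def\h{{\bf h}} \def\p{{\bf p}} \def\w{{\bf w}} \def\x{{\bf x}} \def\y{{\bf y}} \def\z{{\bf z}}
\def\bxi{{\boldsymbol\xi}} \def\bth{{\boldsymbol\theta}} \def\bom{{\boldsymbol\omega}}
\def\bphi{{\boldsymbol\phi}} \def\bmu{{\boldsymbol\mu}} \def\bDel{{\boldsymbol\Delta}}
\def\R{\mathbb R} \def\cL{{\cal L}} \def\cH{{\cal H}} \def\cF{{\cal F}} \def\cN{{\cal N}} \def\cD{{\cal D}}
\DeclareMathOperator{\Var}{Var} \DeclareMathOperator{\tr}{tr} \DeclareMathOperator{\diag}{diag}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\begin{document}

\title{A reduction framework for the optimal polynomial-time error\\ in noisy compressed sensing}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

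\centerline{{\bf Abstract}} \vspace*{0.1in}

For noisy Gaussian linear systems with sparse solutions, the worst-case error of second-order cone programming (SOCP) is known exactly \cite{Sto13}. We ask how small an arbitrary polynomial-time algorithm can make the error. For signals with i.i.d.\ entries, a long-standing conjecture says that the answer is the error of Bayes-optimal approximate message passing (AMP). We prove that this conjecture, taken over all priors and all noisy measurement channels, is equivalent to a statement that contains no threshold: noisy single-index models of generative exponent at least three cannot be learned in polynomial time from $O(d)$ samples in dimension $d$. Such models are believed to require at least $d^{3/2}$ samples. The proof is a polynomial-time reduction that loses nothing in the sampling ratio, the noise level or the error. Under the single-index assumption we then obtain the optimal polynomial-time noise sensitivity for general and for signed sparse vectors. It is the SOCP formula with the $\ell_1$ threshold replaced by a scalar minimax risk.

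\vspace*{0.2in} \noindent {\bf Index Terms: Noisy linear systems; compressed sensing; approximate message passing; average-case reductions; SOCP}.

\section{Introduction}

Noisy compressed sensing asks for a $k$-sparse vector $\x\in\R^n$ given an $m\times n$ matrix $A$ and
\begin{equation}
\y=A\x+\sigma\g. \label{eq:system}
\end{equation}
We take the entries of $A$ and $\g$ to be independent standard normals and work in the linear regime $m=\alpha n$, $k=\beta n$. The standard decoder is the SOCP that minimizes $\|\x\|_1$ subject to $\|\y-A\x\|_2\leq r$. Cand\`es, Romberg and Tao \cite{CRT} bounded its error by a multiple of $r$. Stojnic \cite{Sto13} computed the error exactly. For the best $r$, its worst-case (or \emph{generic}) value is
\begin{equation}
\sigma\sqrt{\frac{\alpha_w}{\alpha-\alpha_w}}, \label{eq:socp}
\end{equation}
where $\alpha_w=\alpha_w(\beta)$ is the threshold of noiseless $\ell_1$ recovery \cite{Don06}. The LASSO obeys the same formula \cite{DMM11}.

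Formula (\ref{eq:socp}) describes one decoder and leaves open what other decoders can do. AMP \cite{DMM09,BM11} with a non-convex denoiser has a slightly better threshold \cite{DJM}. When the entries of $\x$ are i.i.d.\ with a known law, the best version of AMP has an explicit error $E_{amp}$. The error of the posterior mean is also known \cite{RP,BKMMZ}, and in a large region of parameters, the \emph{hard phase}, it is much smaller than $E_{amp}$. It is conjectured that, in the presence of noise, no polynomial-time algorithm improves on $E_{amp}$, and that the same holds when the measurements pass through a nonlinear channel \cite{KMSSZ,BKMMZ,CM22}.

The evidence for this conjecture concerns restricted families of algorithms. Convex penalties do not beat AMP \cite{CM22}, and neither do first-order methods \cite{CMW}. The comparison with polynomial estimators, begun for rank-one matrix estimation in \cite{MW}, was recently extended to growing degrees \cite{Li26,FJSW}. Statements about \emph{all} polynomial-time algorithms need a hardness assumption and a reduction. Reductions are known for sparse PCA, sparse phase retrieval and related problems \cite{BR13,BB19,LBP}, where they determine the order of magnitude of a threshold. We know of no published reduction that reaches the hard phase of (\ref{eq:system}) in the linear regime, where the whole question is about constants.

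In this paper we give such a reduction. It starts from the single-index problem, in which one seeks a direction $\bth\in\R^d$ from Gaussian vectors whose labels depend on their projections on $\bth$. If a label changes neither the mean nor the variance of the projection, then statistical query algorithms and low-degree tests need of the order of $d^{3/2}$ samples or more \cite{DPLB}. We assume only that polynomial-time algorithms need more than $O(d)$. We show that this implies the AMP conjecture for every prior, channel, sampling ratio and positive noise level. The converse also holds, so the conjecture is \emph{equivalent} to our assumption (Theorem \ref{thm:main}). Under the assumption, we also find what replaces (\ref{eq:socp}) when all polynomial-time algorithms are allowed (Theorem \ref{thm:generic}).

The idea is to run AMP backwards. At a fixed point of AMP the remaining error $\w$ has conditional mean zero, and the unexplored part of $A$ carries only second-order information about it. We build that part from single-index samples whose hidden projections are the entries of $\w$. We then write the trajectory of AMP into the matrix, one row and one column at a time. Several ingredients are borrowed. Conditioning on the trajectory is due to Bolthausen \cite{Bol}. Planting a fixed point is familiar from work on the perceptron \cite{DS,Huang}. Negative spikes were used as a source of hardness in \cite{BKW}, and random rotations were used in reductions in \cite{BB19}. As in \cite{Sto13}, one key estimate comes from Gordon's inequality.

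Section \ref{sec:frame} develops the reduction and proves the equivalence. Section \ref{sec:generic} applies it to general and signed sparse vectors. Section \ref{sec:socp} compares the outcome with SOCP, and Section \ref{sec:disc} discusses its limits.

\section{Reduction framework -- general priors and channels}\label{sec:frame}

Fix $\alpha>0$, $\sigma\in(0,1)$, and a random variable $X$ with $EX^2=1-\sigma^2$ and $EX^4<\infty$. Fix also a \emph{channel}, that is, a Markov kernel that maps a real input to a \emph{label}, which is a finite or infinite sequence of reals. We call a vector or matrix \emph{standard} if its entries are i.i.d.\ $\cN(0,1)$. Let $\x$ have $n$ i.i.d.\ entries distributed as $X$, let $m=\lfloor\alpha n\rfloor$, and let $A$ and $\g$ be standard, all independent. We observe $A$ and $\y$, where
\begin{equation}
\z=A\x/\sqrt n+\sigma\g \label{eq:model}
\end{equation}
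and the $y_j$ are independent outputs of the channel on the inputs $z_j$. The identity channel gives (\ref{eq:system}) after rescaling.

Let $Z$ and $N$ be independent standard normals, independent of $X$, and let $Y$ be the output of the channel on $Z$. The functions
\[
e_X(s)=E\Var(X\,|\,\sqrt sX+N),\qquad e_Z(\gamma)=E\Var(Z\,|\,Y,\sqrt\gamma Z+N)
\]
are continuous and nonincreasing. Set $J(\gamma)=(1+\gamma)-(1+\gamma)^2e_Z(\gamma)$ and
\begin{equation}
F(s)=\alpha J\Big(\frac1{\sigma^2+e_X(s)}-1\Big),\qquad s_{amp}=\inf\{s\geq0:F(s)<s\},\qquad E_{amp}=e_X(s_{amp}). \label{eq:se}
\end{equation}
The recursion $s\mapsto F(s)$ is the state evolution of Bayes-optimal AMP \cite{BM11,Ran,BKMMZ}. Started at zero, it converges to the smallest fixed point. That point is $s_{amp}$ whenever $F(s)-s$ turns negative there. In the remaining cases $s_{amp}$ is the limit reached with vanishingly weak side information.

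Our algorithms are randomized. They use exact arithmetic, square roots, comparisons, Gaussian samples and finitely many constants that may depend on the model. The conjecture is the following statement.

\medskip
\noindent{\bf (AMP)} \emph{For every $\alpha$, $\sigma$, $X$ and channel, every $\delta>0$, and every polynomial-time algorithm $\hat\x(A,\y)$,}
\[
P\big(\|\hat\x-\x\|^2\leq n(E_{amp}-\delta)\big)\to0 .
\]

Call a channel \emph{quiet} if $E[Z|Y]=0$ and $E[Z^2|Y]=1$. In the language of \cite{DPLB}, its generative exponent is at least three. Let $\bth$ be a uniformly random unit vector in $\R^d$. A \emph{single-index sample} is a standard vector $\a\in\R^d$ together with the output of the channel on $\sqrt{1-\sigma^2}\,\a^T\bth+\sigma N$, with a fresh $N$. Our assumption is the following.

\medskip
\noindent{\bf (SI)} \emph{For every quiet channel, all $\sigma\in(0,1)$ and $C,\epsilon>0$, and every polynomial-time algorithm that maps $\lfloor Cd\rfloor$ independent samples to a unit vector $\hat\bth$, one has $P(|\hat\bth^T\bth|\geq\epsilon)\to0$.}
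\medskip

Below, $\|\cdot\|$ is the Euclidean or operator norm, and ``w.h.p.'' means with probability tending to one. For random vectors or matrices, $A\approx A'$ means that $\|A-A'\|_F=O_P(1)$. We enlarge the probability space when a coupling requires it. The letters $C$ and $c_0$ denote positive constants that do not depend on $n$ and may change from line to line.

Most of our matrices belong to one family. For $\w\in\R^n$, $\b\in\R^m$ and $Q>0$ put
\begin{equation}
\cL(\w,\b,Q;G)=G\Big(I-\frac{\w\w^T}{nQ}\Big)_+^{1/2}+\frac{\b\w^T}{\sqrt n},
\end{equation}
and let $\cL(\w,\b,Q)$ be its law when $G$ is standard. If $Q=\sigma^2+\|\w\|^2/n$, this is the law of a standard $A$ conditioned on $A\w/\sqrt n+\sigma\g=Q\b$. We will often use three elementary facts.

\begin{lemma}\label{lem:basic}
(i) Suppose that $Q,Q'\leq C$, that $\|\b\|,\|G\|\leq C\sqrt n$, and that $Q-\|\w\|^2/n$ and $Q'-\|\w'\|^2/n$ are at least $c_0$. Then
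\[
\|\cL(\w,\b,Q;G)-\cL(\w',\b',Q';G')\|_F=O\big(\|\w-\w'\|+\|\b-\b'\|+\sqrt n|Q-Q'|+\|G-G'\|_F\big).
\]
(ii) Let $p(A)$ be the probability that a randomized procedure succeeds on the input $A+sG$, with $G$ standard. Then $p(A')\geq p(A)^2\exp(-\|A-A'\|_F^2/s^2)$.

\noindent(iii) If ${\rm KL}(P\|P')\leq C$, an event of $P$-probability $p$ has $P'$-probability at least $e^{-(C+1)/p}$.
\end{lemma}
\begin{proof}
For (i) use $(I-\a\a^T)^{1/2}=I-\a\a^T/(1+\sqrt{1-\|\a\|^2})$. Part (ii) is the Cauchy--Schwarz inequality for the Gaussian likelihood ratio. Part (iii) is the data processing inequality for the indicator of the event.
\end{proof}

By (ii), a squared error of $O(\log n)$ in a simulated matrix costs only a polynomial factor in the probability of success. This is the accuracy we aim for.

\subsection{Sampling a Gaussian error vector}\label{sec:gauss}

A \emph{profile} consists of a noise level $\sigma_0$, column variances $v_1,\dots,v_n\geq0$ and row variances $u_1,\dots,u_m\geq0$. Put
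\[
\bar v=\frac1n\sum_iv_i,\qquad Q=\sigma_0^2+\bar v,\qquad \lambda=\frac1n\sum_j\frac{Q-u_j}{Q^2},\qquad \chi=\frac1n\sum_iv_i^2\cdot\frac1n\sum_j\frac{(Q-u_j)^2}{Q^4}.
\]
The profile is \emph{$K$-regular} if $m/n\leq K$, all $u_j\leq K$, the numbers $\sigma_0^2$, $\bar v$ and all nonzero $v_i$ lie in $[1/K,K]$, and $\chi\leq1-1/K$. In Section \ref{sec:gauss} the profile is $K$-regular and all constants depend only on $K$.

To a vector $\f=(\f^c,\f^r)\in\R^n\times\R^m$ we attach $\w$ and $\bxi$ by $w_i=\sqrt{v_i}f_i^c$ and $\xi_j=\sqrt{u_j}f^r_j$. Accents on $\f$ pass to $\w$ and $\bxi$. For a standard $m\times n$ matrix $G$, define the symmetric matrix $H$ by
\begin{equation}
\f^TH\f=\|\f\|^2-\lambda\|\w\|^2-\frac{\|\bxi\|^2}Q+\frac{\|\bxi-G\w/\sqrt n\|^2}{\sigma_0^2}. \label{eq:H}
\end{equation}
We compare two experiments. The first draws $G$ and then $\f\sim\cN(0,H^{-1})$. The second draws a standard $\f$ and then a matrix from $\cL(\w,\bxi/Q,Q)$. We will show that they can be coupled within distance $O_P(1)$.

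\subsubsection{Lower-bounding $H$}

Columns with $v_i=0$ contribute an identity block to $H$. We delete them here and in Section \ref{sec:det}, keeping the normalization by $n$. The $\f^r$ block of $H$ is diagonal, with entries $(\sigma_0^2Q+\bar vu_j)/(\sigma_0^2Q)\geq1$. Minimizing (\ref{eq:H}) over $\f^r$ leaves $\w^TS\w$, where
\[
S=S_0+\frac1nG^T\diag(T_j)G,\qquad S_0=\diag(1/v_i-\lambda),\qquad T_j=\frac{Q-u_j}{\sigma_0^2Q+\bar vu_j}.
\]
Direct computation gives
\begin{equation}
1+T_j\bar v=\frac{Q^2}{\sigma_0^2Q+\bar vu_j},\qquad \frac{T_j}{1+T_j\bar v}=\frac{Q-u_j}{Q^2}. \label{eq:T}
\end{equation}
In particular $1+T_jk\geq c_0$ for $0\leq k\leq\bar v+c_0$. For positive $k$ in this range, define $\tau(k)>-\min_i1/v_i$ by $\frac1n\sum_i\pi_i=k$, where $\pi_i=(1/v_i+\tau(k))^{-1}$. Set
\[
\Lambda(k)=\frac1n\sum_j\frac{T_j}{1+T_jk},\qquad t(k)=\tau(k)+\lambda-\Lambda(k),\qquad \chi(k)=\frac{\sum_i\pi_i^2}{nk^2}\cdot\frac1n\sum_j\Big(\frac{T_jk}{1+T_jk}\Big)^2 .
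\]
By (\ref{eq:T}), $\Lambda(\bar v)=\lambda$, $\tau(\bar v)=t(\bar v)=0$ and $\chi(\bar v)=\chi$. Differentiation gives $t'(k)=-(1-\chi(k))/(\frac1n\sum_i\pi_i^2)$. Both factors of $\chi(k)$ are nondecreasing in $k$. For the first this follows from $(\sum\pi_i^2)^2\leq\sum\pi_i\sum\pi_i^3$. Hence
\begin{equation}
\chi(k)\leq1-1/K\quad\mbox{for }0<k\leq\bar v, \label{eq:chik}
\end{equation}
and $t(\cdot)$ is a decreasing bijection from $(0,\bar v]$ to $[0,\infty)$. Since $t''$ is bounded near $\bar v$, we can also fix $k_1>\bar v$, as close to $\bar v$ as we wish, with $t(k_1)\leq-c_0$.

We use Gordon's inequality \cite{Gordon} in the following form (see also \cite{TOH}). Let $(\w,\f^r)$ and $\a$ range over compact sets, let $\psi(\w,\f^r,\a)$ be continuous, and let $\g,\h$ be independent standard vectors. Then for every real $s$,
\[
P\big(\min_{\w,\f^r}\max_\a\,(\a^TG\w+\psi)<s\big)\leq2P\big(\min_{\w,\f^r}\max_\a\,(\|\w\|\g^T\a+\|\a\|\h^T\w+\psi)\leq s\big).
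\]
If $\|G\|\leq C\sqrt n$, then $\lambda_{\min}(S)$ is the minimum of (\ref{eq:H}) over $\|\w\|=1$ and $\f^r$ in a fixed ball. The last term of (\ref{eq:H}) is at least $\max_\a(2\a^T(\bxi-G\w/\sqrt n)-\sigma_0^2\|\a\|^2)$, where $\a$ ranges over a large fixed ball. When $\|\g\|,\|\h\|\leq C\sqrt n$, the comparison replaces this maximum by
\[
\frac1{\sigma_0^2}\Big(\Big\|\bxi+\frac{\g}{\sqrt n}\Big\|+\frac{\h^T\w}{\sqrt n}\Big)_+^2\ \geq\ \frac{\|\bxi+\g/\sqrt n\|^2}{\sigma_0^2+k_1}-\frac{(\h^T\w)^2}{nk_1},
\]
where we used the Cauchy--Schwarz inequality. The coefficient of $(f_j^r)^2$ is now $1-u_j/Q+u_j/(\sigma_0^2+k_1)$, which is positive. Minimizing over $\f^r$ leaves
\[
\w^TS_0\w+\frac1n\sum_j\frac{g_j^2T_j}{1+T_jk_1}-\frac{(\h^T\w)^2}{nk_1}.
\]
With $\pi_i$ evaluated at $k_1$, we have $(\h^T\w)^2\leq\sum_i\pi_ih_i^2\cdot\sum_iw_i^2/\pi_i$. The sums involving $g_j^2$ and $h_i^2$ concentrate exponentially. So, outside an event of exponentially small probability, the last display is at least $-\lambda+\Lambda(k_1)-\tau(k_1)=-t(k_1)$ minus an arbitrarily small constant, for all unit $\w$. We conclude that the event
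\[
{\cal E}=\{S\succeq c_0I,\ \|G\|\leq C\sqrt n\}
\]
fails with exponentially small probability. On ${\cal E}$ the matrix $H$ is bounded, and both its $\f^r$ block and the Schur complement of that block are bounded below. Therefore, for some $\kappa=\kappa(K)\in(0,1)$,
\begin{equation}
\kappa I\preceq H\preceq\kappa^{-1}I\quad\mbox{on }{\cal E}. \label{eq:Hbound}
\end{equation}

\subsubsection{Concentration of $\log\det H$}\label{sec:det}

We need $\log\det H$ up to $O_P(1)$, and we follow the usual method of Gaussian integration by parts and the Poincar\'e inequality \cite{PS}. In this subsection expectations carry the weight $(1-{\rm dist}_F(G,{\cal E})/(c_0\sqrt n))_+$, with $c_0$ so small that $S$ stays bounded below on its support. The weight differs from one with exponentially small probability, so the terms that it creates are exponentially small.

For $0\leq t\leq n$ let $R=(S+tI)^{-1}$ and $\epsilon_t=n^{-1}(1+t)^{-2}$. Let $\g_j$ be the rows of $G$. For a deterministic diagonal matrix $M$ of bounded norm put $r(M)=\tr(MR)/n$ and $r_j(M)=\g_j^TMR\g_j/n$. Integration by parts in $\g_j$ gives
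\[
Er_j(M)=Er(M)-T_jE[r(M)r_j(I)]-T_jn^{-2}E[\g_j^TRMR\g_j].
\]
The last term is $O(\epsilon_t)$. The gradient of $r(M)$ in $G$ has norm $O(\epsilon_t)$, so its standard deviation is $O(\epsilon_t)$ as well. Thus $Er_j(M)=Er(M)(1-T_jEr_j(I))+O(\epsilon_t)$.

Let $\bar k=Er(I)$, and let $k(t)$ be the inverse of $t(\cdot)$. Suppose that $|\bar k-k(t)|$ is at most a small constant. Taking first $M=I$ and then a general $M$, we get $Er_j(M)=Er(M)/(1+T_j\bar k)+O(\epsilon_t)$. The identity $R(S+tI)=I$ then gives
\[
\frac1n\tr M=Er\big((S_0+t+\Lambda(\bar k))M\big)+O(\epsilon_t).
\]
With $M=(S_0+t+\Lambda(\bar k))^{-1}$, this says that $\bar k$ is a fixed point, up to $O(\epsilon_t)$, of the map $k\mapsto\frac1n\tr(S_0+t+\Lambda(k))^{-1}$. The map fixes $k(t)$, has derivative $\chi(k(t))$ there, and has a bounded second derivative nearby. By (\ref{eq:chik}), $|\bar k-k(t)|=O(\epsilon_t)$. Our supposition holds at $t=n$, where both numbers are $O(1/n)$. By continuity it holds for all $t\in[0,n]$.

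Now consider $\sum_i\log(1/v_i+\tau(k))+\sum_j\log(1+T_jk)-nk\Lambda(k)$ at $k=k(t)$. Its derivative in $t$ is $nk(t)$, while that of $E\log\det(S+tI)$ is $n\bar k$. At $t=n$ the two functions differ by $O(1)$, and $\int_0^nn\epsilon_t\,dt\leq1$. So they differ by $O(1)$ at $t=0$. The gradients of $\log\det S$ and $\tr S^{-1}$ in $G$ are bounded, so both have $O_P(1)$ fluctuations. Adding the contributions of the $\f^r$ block and of the scaling by $\sqrt{v_i}$, and using (\ref{eq:T}), we obtain
\begin{equation}
\log\det H=m\log(Q/\sigma_0^2)-n\lambda\bar v+O_P(1),\qquad \tr S^{-1}=n\bar v+O_P(1). \label{eq:logdet}
\end{equation}

\subsubsection{Matching the two experiments}

Let ${\sf q}$ be the law of $(\f,G)$ in the first experiment, with $\f$ taken standard off ${\cal E}$. Put $Q_\w=\sigma_0^2+\|\w\|^2/n$. Let ${\sf p}$ be the image of the standard Gaussian measure under the bijection
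\begin{equation}
(\f,G)\mapsto\big(\f,\cL(\w,\bxi/Q_\w,Q_\w;G)\big). \label{eq:bij}
\end{equation}
By the description of $\cL$ as a conditional law, the density of ${\sf p}$ with respect to the standard Gaussian measure is
\[
(Q_\w/\sigma_0^2)^{m/2}\exp\Big(\frac{\|\bxi\|^2}{2Q_\w}-\frac{\|\bxi-G\w/\sqrt n\|^2}{2\sigma_0^2}\Big).
\]
On ${\cal E}$ we therefore have
\[
2\log\frac{d\sf q}{d\sf p}=\log\det H+\lambda\|\w\|^2+\|\bxi\|^2\Big(\frac1Q-\frac1{Q_\w}\Big)-m\log\frac{Q_\w}{\sigma_0^2}.
\]
Under ${\sf q}$ the nonzero part of $\w$ is $\cN(0,S^{-1})$ given $G$, so $Q_\w-Q=O_P(n^{-1/2})$ by (\ref{eq:logdet}). Let ${\cal E}_l$ be the part of ${\cal E}$ on which $\sqrt n|Q_\w-Q|$ and the first error term in (\ref{eq:logdet}) are at most $l$ in absolute value. Expand the last display in $Q_\w-Q$. Since $n\lambda=m/Q-\sum_ju_j/Q^2$, the linear term is $(Q_\w-Q)(\|\bxi\|^2-\sum_ju_j)/Q^2$. Hence
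\[
\log\frac{d\sf q}{d\sf p}\leq C_l\Big(1+n^{-1/2}\Big|\|\bxi\|^2-\sum_ju_j\Big|\Big)\quad\mbox{on }{\cal E}_l .
\]
Under ${\sf p}$ the right side has bounded exponential moments of any fixed order as $n\to\infty$. So $\int_{{\cal E}_l}(d{\sf q}/d{\sf p})^2d{\sf p}$ is bounded for each $l$.

If ${\cal E}_l\setminus{\cal E}_{l-1}$ has ${\sf q}$-probability $q_l$, then ${\sf q}$ conditioned on this set has divergence at most $C_l+2\log(1/q_l)$ from ${\sf p}$. Talagrand's inequality \cite{Tal} states that a law with divergence $D$ from the standard Gaussian measure can be coupled to it with mean squared distance at most $2D$. Pull each conditioned law back by (\ref{eq:bij}), apply this inequality, and mix the couplings with weights $q_l$, using any coupling off ${\cal E}$. The resulting distance has bounded second moment on each ${\cal E}_l$, so it is $O_P(1)$. Lemma \ref{lem:basic}(i) carries this through (\ref{eq:bij}) and lets us replace $Q_\w$ by $Q$. We have proved the following.

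\begin{lemma}\label{lem:gauss}
For a $K$-regular profile, (\ref{eq:Hbound}) holds w.h.p. If $G$ is standard and $\f^\circ\sim\cN(0,H^{-1})$ given $G$, then there is a coupling with an independent standard pair $\tilde\f,\tilde G$ such that
\[
\f^\circ\approx\tilde\f,\qquad G\approx\cL(\tilde\w,\tilde\bxi/Q,Q;\tilde G).
\]
The bounds are uniform over $K$-regular profiles.
\end{lemma}

\subsection{Planting an unknown error vector}

Lemma \ref{lem:gauss} plants a Gaussian vector that we draw ourselves. We now plant a non-Gaussian vector that we do not know and that we see only through single-index samples.

\subsubsection{Piecewise constant variances}

A \emph{class} is a set of columns, or a set of rows, on which the variance is constant. Let $I_1,I_2,\dots$ be disjoint classes of sizes $N_1,N_2,\dots$. They need not cover all indices. A subscript $l$ denotes restriction to $I_l$.

\begin{lemma}\label{lem:rot}
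For every $K$ there is a $\kappa_0>0$ with the following property. Take a $K$-regular profile, a number $c\in[1-\kappa_0,1]$, and $d$ with $c_0n\leq d\leq\kappa_0\min_lN_l$. Let the vector $\f$, indexed by the classes, and the unit vector $\bth\in\R^d$ be measurable with respect to a $\sigma$-field $\cH$, and let $\|\f_l\|^2=N_l+O_P(\sqrt n)$. Given $\cH$, let $U$ have independent rows $\cN(cf_i\bth,I-c^2\bth\bth^T)$. Extend $\f$ to the remaining indices by independent standard normals.

Then a polynomial-time procedure that sees only $U$, $c$, the profile and the classes outputs a matrix $\hat A\approx A$, where $A$ has law $\cL(\w,\bxi/Q,Q)$ given $\cH$ and $\f$.
\end{lemma}
\begin{proof}
\emph{The procedure.} Draw a standard $G$, and let $\Sigma$ be the principal submatrix of $H^{-1}$ on the classes. By (\ref{eq:Hbound}), $\kappa I\preceq\Sigma\preceq\kappa^{-1}I$ w.h.p. By Lemma \ref{lem:gauss}, $\|\f_l^\circ\|^2=N_l+O_P(\sqrt n)$. Since $\|\f_l^\circ\|^2$ concentrates given $G$, the $I_l$ block of $\Sigma$ has trace $N_l+O_P(\sqrt n)$.

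Put $c_l=c(1-d/N_l)$. Form $\Phi$ by drawing $d$ independent columns from $\cN(0,\Sigma-\kappa I)$ and dividing the rows in $I_l$ by $c_l$. We can write $U=\bom\bth^T+\Gamma(I-\bth\bth^T)$, where $\bom=c\f+\sqrt{1-c^2}\,\g$ and $\Gamma,\g$ are standard. As $\|\bom_l\|=\sqrt{N_l}+O_P(1)$, rotation invariance shows that the singular values of $U_l$ are within $O_P(1)$ of those of a standard matrix. The usual bounds on extreme singular values of Gaussian matrices give
\[
s_{\min}(U_l)\geq\sqrt{N_l}-\sqrt d-O_P(1),\qquad c_l\|\Phi_l\|\leq\sqrt{(1-\kappa)N_l}+\sqrt{d/\kappa}+O_P(1).
\]
So for small $\kappa_0$ we have $\|\Phi_l\|<s_{\min}(U_l)$ for all $l$ w.h.p.

Draw a uniformly random $N_l\times d$ matrix $\Pi_l$ with orthonormal columns. Let $Y_l^TY_l$ be the Cholesky factorization of the positive definite matrix $U_l^TU_l-\Phi_l^T(I-\Pi_l\Pi_l^T)\Phi_l$, and set
\[
\Phi_l'=(I-\Pi_l\Pi_l^T)\Phi_l+\Pi_lY_l .
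\]
Then $\Phi_l'$ and $U_l$ have the same Gram matrix. Draw $O_l$ uniformly among the orthogonal matrices with $O_l\Phi_l'=U_l$. If one of the high-probability events above fails, draw all $O_l$ uniformly with no constraint. Let $O$ act as $O_l$ on $I_l$ and as the identity elsewhere, and let $O^c$ and $O^r$ be its column and row parts. The output is $\hat A=O^rG(O^c)^T$.

\emph{Two symmetries.} Put $\f_l^*=O_l^T\f_l$. The matrix $\Phi'$ depends on $U$ only through the $U_l^TU_l$, so rotating $U_l$ from the left rotates $O_l$ in the same way. Given $\cH$ and $\bom$, the law of $U$ is invariant under classwise rotations that fix $\bom$. Given $\cH$ alone, it is invariant under those that fix $\f$. Hence:
\begin{itemize}
\item[(a)] Given $(\cH,\bom,G,\Phi,\Phi')$, and barring failure, the $O_l$ are independent and uniform subject to $O_l\Phi_l'\bth=\bom_l$.
\item[(b)] Given $(\cH,G,\f^*)$, the $O_l$ are independent and uniform subject to $O_l\f_l^*=\f_l$.
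\end{itemize}

\emph{The law of $\f^*$.} Let $\bphi=\Phi\bth$. The vector $\Phi_l'\bth$ has norm $\|\bom_l\|$. It is the sum of $(I-\Pi_l\Pi_l^T)\bphi_l$ and a uniformly oriented vector in the range of $\Pi_l$, which is a uniformly random subspace. Its law is therefore invariant under rotations that fix $\bphi_l$, and $\bphi_l^T\Phi_l'\bth=(1-d/N_l)\|\bphi_l\|^2+O_P(\sqrt n)$. By (a), $\f_l^*$ equals $(c+O_P(n^{-1/2}))\Phi_l'\bth$ plus a uniformly oriented orthogonal vector.

It follows that $\bphi_l^T\f_l^*=c_l\|\bphi_l\|^2+O_P(\sqrt n)$. It also follows that, given $(\cH,G,\Phi)$, the components of the $\f_l^*$ orthogonal to the $\bphi_l$ have independent uniform directions. Since $c_l^2\|\bphi_l\|^2=(1-\kappa)N_l+O_P(\sqrt n)$, these components have squared norms $\kappa N_l+O_P(\sqrt n)$. Thus
\[
\f_l^*\approx\f_l^\circ:=c_l\bphi_l+\sqrt\kappa\,\g_l'
\]
for a standard $\g'$ independent of $(\cH,G,\Phi)$. Given $(\cH,G)$, the vector $\f^\circ$ is exactly $\cN(0,\Sigma)$. Extend it to a sample of $\cN(0,H^{-1})$ and apply Lemma \ref{lem:gauss}. This gives a standard pair $(\tilde\f,\tilde G)$, independent of $\cH$, with $\tilde\f_l\approx\f_l^*$ and $G\approx\cL(\tilde\w,\tilde\bxi/Q,Q;\tilde G)$. We redraw the pair from its conditional law given $(\cH,G,\f^*)$, independently of $O$. Outside the classes we let $\f=\tilde\f$.

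\emph{The law of the output.} Let $\Omega_l$ be the plane rotation that takes the direction of $\tilde\f_l$ to that of $\f_l^*$. Then $\|\Omega_l-I\|_F=O_P(n^{-1/2})$. Define $\tilde O$ like $O$, with blocks $O_l\Omega_l$. By (b), the law of $\tilde O$ given $(\cH,G,\f^*,\tilde\f,\tilde G)$ depends only on $\f$ and $\tilde\f$. So $G'=\tilde O^r\tilde G(\tilde O^c)^T$ is standard and independent of $(\cH,\tilde\f)$. Moreover $\tilde O\tilde\f\approx\f$, and $\tilde O$ commutes with the scaling by the variances. Lemma \ref{lem:basic}(i) now gives
\[
\hat A\approx\tilde O^rG(\tilde O^c)^T\approx\cL(\tilde O^c\tilde\w,\tilde O^r\tilde\bxi/Q,Q;G')\approx\cL(\w,\bxi/Q,Q;G').\qedhere
\]
\end{proof}

The estimates are uniform, so the lemma also applies to an $\cH$-measurable profile and classes that satisfy its conditions w.h.p.

\subsubsection{General variances}\label{sec:genvar}

The conditional variances at a fixed point of AMP are not piecewise constant, and rounding them would cost a squared error of order $n$. We correct the rounding with a second use of Lemma \ref{lem:rot}.

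Let $(V_i,w_i)_{i\leq n}$ and $(W_j,\xi_j)_{j\leq m}$ be independent copies of bounded pairs $(V,w)$ and $(W,\xi)$. Assume that $E[w^2|V]=V$ and $E[\xi^2|W]=W$, that $V$ and $W$ take values in $\{0\}\cup[\epsilon,M^2]$, and that $EV>0$. With $Q_*=\sigma_0^2+EV$, assume also that
\begin{equation}
\alpha\,EV^2\,E(Q_*-W)^2<Q_*^4. \label{eq:stable}
\end{equation}
Call a column or row \emph{active} if its variance is nonzero. To treat both kinds together, we write $(V_i,w_i)$ for the pair of any active index $i$. Let $\cD$ be a $\sigma$-field containing all the pairs. Suppose that we see the variances and, for each active $i$, a vector in $\R^d$ with law
\begin{equation}
\a_i\sim\cN\Big(\sqrt{1-\eta}\,\frac{w_i}{\sqrt{V_i}}\,\bth,\ I-(1-\eta)\bth\bth^T\Big), \label{eq:samples}
\end{equation}
independently given $\cD$ and $\bth$.

Cut $[\epsilon,M^2]$ into intervals of length at most $h$. Separately for columns and rows, sort the indices whose variance falls in a given interval, and split them into consecutive classes of sizes between $\pi n$ and $2\pi n$. This is possible w.h.p.\ if the constant $\pi$ is small enough given $h$. Give each class the average of its variances. Together with $\sigma_0$, and zero variances on the inactive indices, this defines a profile. By Jensen's inequality and (\ref{eq:stable}), it is $K$-regular w.h.p., with $K$ independent of $h$ and $\pi$. Its $Q$ is $Q_*+O_P(n^{-1/2})$.

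Take $\kappa_0=\kappa_0(K)$ from Lemma \ref{lem:rot}, and let $\eta$ be so small that $c:=(1-\eta)\sqrt{1-2\eta}\geq1-\kappa_0$. For an active $i$ with class variance $v$, put
\[
f_i=\frac{w_i}{\sqrt v},\qquad r_i=\frac{V_i}v,\qquad \beta_i=1-\eta-(1-2\eta)r_i,\qquad \zeta_i=\frac{c^2(r_i-1)}{\beta_i}.
\]
Then $\|\f_l\|^2=N_l+O_P(\sqrt n)$. The variances in a class span a range of length at most $h$, and these lengths sum to at most $2M^2$. So $|r_i-1|\leq h/\epsilon$ and $\sum_i(r_i-1)^2\leq4\pi nhM^2/\epsilon^2$. Let $D=\lfloor\kappa_0\pi n\rfloor$. We can fix $h$ first and $\pi$ afterwards so that
\[
\beta_i\geq\eta/2,\qquad|\zeta_i|\leq1/4,\qquad\sum_i\zeta_i^2\leq D/2 .
\]

Consider now a second profile. It has squared noise level $1/2$, one class of $D$ columns of variance $1/2$, and one row of variance $1+2\zeta_i$ for each active $i$. Its $Q$ is $1$ and its $\chi$ is $\sum_i\zeta_i^2/D\leq1/2$, so it is $K'$-regular for a constant $K'$. Let $d=\lfloor\iota n\rfloor$, with $\iota>0$ small in terms of all earlier constants. Draw a standard $D\times d$ matrix $\Xi$ and put $\p=\Xi\bth$. Given $(\cD,\bth,\p)$, the matrix $\Xi$ is a valid input for Lemma \ref{lem:rot} with the second profile, the vector $\p$, and $1$ in place of $c$. The lemma outputs $\hat\Gamma\approx\Gamma$. The rows belong to no class, so their part of the planted vector is Gaussian. Averaging over it, we find that given $(\cD,\bth,\p)$ the rows of $\Gamma$ are independent with
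\[
\Gamma_i\sim\cN(0,I+\zeta_i\p\p^T/D).
\]

W.h.p.\ $(1-\eta)\|\Xi\|^2<D$. Form $\a_i'$ by adding independent $\cN(0,I-(1-\eta)\Xi\Xi^T/D)$ noise to $\sqrt{(1-\eta)/D}\,\Xi\a_i$. Given $(\cD,\bth,\Xi,\Gamma)$ these vectors are independent, with
\[
\a_i'\sim\cN\Big((1-\eta)\frac{w_i}{\sqrt{V_i}}\frac\p{\sqrt D},\ I-(1-\eta)^2\frac{\p\p^T}D\Big).
\]
This law depends on $\Xi$ only through $\p$. Hence, given $(\cD,\bth,\p)$, the vectors $\sqrt{(1-2\eta)r_i}\,\a_i'+\sqrt{\beta_i}\,\Gamma_i$ are independent. Since $c^2r_i-\beta_i\zeta_i=c^2$, they have laws
\[
\cN\big(cf_i\p/\sqrt D,\ (1-\eta)I-c^2\p\p^T/D\big).
\]
Let $\hat U$ be the computable matrix with rows $\sqrt{(1-2\eta)r_i}\,\a_i'+\sqrt{\beta_i}\,\hat\Gamma_i$. By Lemma \ref{lem:basic}(i), replacing $\p/\sqrt D$ by $\bth'=\p/\|\p\|$ costs $O_P(1)$. So $\hat U\approx U$ for a matrix $U$ such that, with a fresh standard $G$, the rows of $U+\sqrt\eta\,G$ are independent $\cN(cf_i\bth',I-c^2\bth'\bth'^T)$ given $(\cD,\bth')$. This is a valid input for Lemma \ref{lem:rot} with the first profile, in dimension $D$. We record the outcome.

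\begin{lemma}\label{lem:plant}
In the above setting, for every small enough $\eta>0$ there are $\iota\in(0,1)$ and two polynomial-time procedures with the following properties when $d=\lfloor\iota n\rfloor$. The first maps the variances and the vectors (\ref{eq:samples}) to a matrix $\hat U\approx U$. The second maps the variances and $U+\sqrt\eta\,G$, with a fresh standard $G$, to a matrix $\hat A_*\approx A_*$, where $A_*$ has law $\cL(\w,\bxi/Q_*,Q_*)$ given $\cD$.
\end{lemma}

\subsection{Running AMP backwards}

We return to the model (\ref{eq:model}) and fix $\delta\in(0,E_{amp}]$.

\subsubsection{Choosing a fixed point}

Lemma \ref{lem:plant} needs bounded errors, variances that are zero or bounded below, and the strict inequality (\ref{eq:stable}). We obtain all three by giving the reduction a little side information. We also inflate the signal slightly, which leaves room for the noise in Lemma \ref{lem:basic}(ii).

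For $\nu<1$ close to one, let $\tilde X=X/\nu$ and $\sigma_0^2=1-E\tilde X^2>0$. Let $B$ and $B'$ be independent Brownian motions, and put
\[
R_s=s\tilde X+B_s,\qquad R'_\gamma=\gamma Z+B'_\gamma .
\]
Let $\Theta$ be independent and uniform on $[\epsilon,2\epsilon]$. Let $V_s^0$ be the conditional variance of $\tilde X$ given $\Theta$, $\tilde X1_{\{|\tilde X|>M\}}$ and the path of $R$ up to time $s$. It is a continuous supermartingale with values in $[0,M^2]$. Let $\cF_s$ contain the same information and, on the event $\min_{s'\leq s}V^0_{s'}\leq\Theta$, also the value of $\tilde X$. Define $\cF'_\gamma$ in the same way from $Z$ and $R'$, with its own threshold and with $Y$ included from the start. Put
\[
V_s=\Var(\tilde X|\cF_s),\qquad W_\gamma=\Var(Z|\cF'_\gamma),\qquad \tilde e_X(s)=EV_s,\qquad \tilde e_Z(\gamma)=EW_\gamma .
\]
The following properties hold for $\tilde X$, and likewise for $Z$.
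\begin{itemize}
\item We have $V_s\in\{0\}\cup[\epsilon,M^2]$ and $|\tilde X-E[\tilde X|\cF_s]|\leq2M$.
\item The function $\tilde e_X$ is nonincreasing. It is continuous because $\Theta$ has a density.
\item Optional stopping gives $0\leq EV_s^0-\tilde e_X(s)\leq2\epsilon$. By Fatou's lemma, $EV_s^0\to E\Var(\tilde X|R_s)$ as $M\to\infty$.
\item The best linear estimate from the increment of $R$ gives
\begin{equation}
\tilde e_X(s+h)\leq E\frac{V_s}{1+hV_s}=\tilde e_X(s)-hEV_s^2+O(h^2). \label{eq:incr}
\end{equation}
\end{itemize}

Define $\tilde J$ and $\tilde F$ as $J$ and $F$ were defined, using $\sigma_0$, $\tilde e_X$ and $\tilde e_Z$. The process $\Psi(\gamma)=E[Z-B'_\gamma|\cF'_\gamma]$ is a martingale. Since $Z-B'_\gamma=(1+\gamma)Z-R'_\gamma$, we have
\begin{equation}
Z-B'_\gamma-\Psi(\gamma)=(1+\gamma)(Z-E[Z|\cF'_\gamma]),\qquad E\Psi(\gamma)^2=\tilde J(\gamma). \label{eq:Psi}
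\end{equation}
So $\tilde J$ and $\tilde F$ are nonnegative, continuous and nondecreasing.

By (\ref{eq:se}) there is an $\bar s$ with $F(\bar s)<\bar s$ and $e_X(\bar s)>E_{amp}-\delta/2$. Monotone functions that converge pointwise to a continuous limit converge locally uniformly. We can therefore fix $\nu$, $M$ and $\epsilon$ so that $\tilde F(\bar s)<\bar s$ and $\nu^2\tilde e_X(\bar s)>E_{amp}-\delta/2$.

For $0<s_0<\bar s-\tilde F(\bar s)$, the sequence $s_{t+1}=s_0+\tilde F(s_t)$ increases to the smallest solution $s_*=s_*(s_0)\leq\bar s$ of $s=s_0+\tilde F(s)$. Both $s_*(s_0)$ and $\tilde e_X(s_*(s_0))$ are monotone in $s_0$. Fix an $s_0$ at which both have finite derivatives. For $t=0,1,\dots$ and for $t=*$, set
\[
Q_t=\sigma_0^2+\tilde e_X(s_t),\qquad\gamma_t=1/Q_t-1,\qquad\Psi_t=\Psi(\gamma_t),
\]
\[
w_t=\tilde X-E[\tilde X|\cF_{s_t}],\qquad b_t=Z-B'_{\gamma_t}-\Psi_t .
\]

\begin{lemma}\label{lem:fixed}
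The pairs $(V,w)=(V_{s_*},w_*)$ and $(W,\xi)=(W_{\gamma_*},Q_*b_*)$ satisfy the assumptions of Section \ref{sec:genvar}, and $\nu^2EV>E_{amp}-\delta/2$. The numbers $Q_t-Q_*$, $E(w_t-w_*)^2$ and $E(b_t-b_*)^2$ decay geometrically.
\end{lemma}
\begin{proof}
By (\ref{eq:Psi}), $\xi=Z-E[Z|\cF'_{\gamma_*}]$. Only (\ref{eq:stable}) and the decay need proof.

Inequality (\ref{eq:incr}) for $Z$ gives $\tilde J(\gamma_*+h)-\tilde J(\gamma_*)\geq hE(1-W/Q_*)^2-O(h^2)$. For $\tilde X$ it shows that raising $s_*$ by $h$ raises the argument of $\tilde J$ by at least $hEV^2/Q_*^2-O(h^2)$. Thus
\[
\tilde F(s_*+h)-\tilde F(s_*)\geq\chi_*h-O(h^2),\qquad\chi_*=\alpha\,EV^2\,E(Q_*-W)^2/Q_*^4 .
\]
For small $a>0$ take $h=s_*(s_0+a)-s_*(s_0)\leq Ca$. The fixed point equation gives $h\geq a+\chi_*h-O(h^2)$, so $\chi_*\leq1-1/C$. This is (\ref{eq:stable}).

Next let $a=s_{t+1}-s_t$. Then $s_t$ solves the fixed point equation with $s_0-a$ in place of $s_0$, so $s_*(s_0-a)\leq s_t$. For large $t$, both $s_*-s_t$ and $Q_t-Q_*$ are therefore at most $C(s_{t+1}-s_t)$. Hence both decay geometrically. Finally, $E(w_t-w_*)^2=Q_t-Q_*$ and $E(b_t-b_*)^2\leq2(\gamma_*-\gamma_t)+2(s_*-s_{t+1})/\alpha$.
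\end{proof}

\subsubsection{Rebuilding the matrix}

Extend the notation by $w_{-1}=\tilde X$, $b_{-1}=Z$, $Q_{-1}=1$ and $\gamma_{-1}=\Psi_{-1}=0$. For $t\geq0$ put
\[
\Delta_t=w_{t-1}-w_t,\qquad\mu_t=\Psi_t-\Psi_{t-1},\qquad q_t=Q_{t-1}-Q_t=E\Delta_t^2,\qquad p_t=s_{t+1}-s_t=\alpha E\mu_t^2,
\]
and
\begin{align}
h_t&=\sqrt{p_t}\,w_t+\frac{B_{s_{t+1}}-B_{s_t}}{\sqrt{p_t}}=\frac{R_{s_{t+1}}-R_{s_t}}{\sqrt{p_t}}-\sqrt{p_t}\,E[\tilde X|\cF_{s_t}],\label{eq:h}\\
h_t'&=\sqrt{q_t}\,b_{t-1}+\frac{Q_t(B'_{\gamma_t}-B'_{\gamma_{t-1}})}{\sqrt{q_t}}=\frac{Q_tR'_{\gamma_t}-Q_{t-1}R'_{\gamma_{t-1}}}{\sqrt{q_t}}-\sqrt{q_t}\,\Psi_{t-1}.\label{eq:hp}
\end{align}
The variables $\Delta_t,h_t$ are $\cF_{s_*}$-measurable, and $\mu_t,h_t'$ are $\cF'_{\gamma_*}$-measurable. The reduction will know them.

Give each of the $n$ columns an independent copy of the variables built from $X$, and each of the $m$ rows an independent copy of those built from $Z$. Bold letters denote the resulting vectors. Let $\cH(s,\gamma)$ be generated by $\x,\z,\y$, the thresholds, and the Brownian motions $B$ up to time $s$ and $B'$ up to time $\gamma$. Let $\cD=\cH(s_*,\gamma_*)$.

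Start from a matrix $\hat A\approx A_*$, where $A_*$ has law $\cL(\w_*,\b_*,Q_*)$ given $\cD$. Let $T=\lceil C\log n\rceil$ with $C$ large. For $t=T,T-1,\dots,0$ perform the following two steps.
\begin{enumerate}
\item \emph{Row step.} With $\e=\bmu_t/\|\bmu_t\|$, replace $\hat A$ by $(I-\e\e^T)\hat A+\e\h_t^T$.
\item \emph{Column step.} With $\e=\bDel_t/\|\bDel_t\|$, replace $\hat A$ by $\hat A(I-\e\e^T)+\h_t'\e^T$.
\end{enumerate}
We skip the row step if $p_t=0$ and the column step if $q_t=0$. If a vector to be normalized vanishes, $\e$ is any fixed unit vector.

Alongside $\hat A$ we construct an ideal matrix whose conditional laws are as follows.
\begin{center}
\begin{tabular}{lll}
before the row step: & $\cL(\w_t,\b_t,Q_t)$ & given $\cH(s_{t+1},\gamma_t)$,\\
between the steps: & $\cL(\w_t,\b_t+\bmu_t,Q_t)$ & given $\cH(s_t,\gamma_t)$,\\
after the column step: & $\cL(\w_{t-1},\b_{t-1},Q_{t-1})$ & given $\cH(s_t,\gamma_{t-1})$.
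\end{tabular}
\end{center}
By Lemmas \ref{lem:basic}(i) and \ref{lem:fixed}, at $t=T$ the ideal matrix can be chosen within $O_P(1)$ of $\hat A$. By Chebyshev's inequality, w.h.p.\ all $-1\leq t\leq T$ satisfy
\begin{equation}
\|\w_t\|^2/n\leq Q_t-\sigma_0^2/2,\qquad\|\b_t\|^2\leq Cn. \label{eq:typ}
\end{equation}
The error bounds below are taken on this event. Where a bound needed for a construction fails, we draw the next ideal matrix afresh from its required law.

\emph{Row step.} Let the ideal matrix be $\cL(\w_t,\b_t,Q_t;G)$. By (\ref{eq:h}), $\h_t=\sqrt{p_t}\,\w_t+\g$, where $\g$ is standard and independent of $G$ and $\cH(s_t,\gamma_t)$. The matrix $G'=(I-\e\e^T)G+\e\g^T$ is thus standard and independent of $\cH(s_t,\gamma_t)$. Let the new ideal matrix be $A=\cL(\w_t,\b_t+\bmu_t,Q_t;G')$. It agrees with the old one after multiplication by $I-\e\e^T$ on the left, and
\begin{equation}
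\|A^T\e-\h_t\|\leq\frac{|\g^T\w_t|}{\|\w_t\|}+|\e^T\b_t|+\big|\|\bmu_t\|-\sqrt{np_t}\big|. \label{eq:rowerr}
\end{equation}

\emph{Column step.} Write $Q=Q_{t-1}$, $Q'=Q_t$ and $q=q_t$, so that $\gamma_t-\gamma_{t-1}=q/(QQ')$. Let $\g$ be the normalized increment of $B'$, which is standard and independent of $\cH(s_t,\gamma_{t-1})$. Then
\[
\b_t+\bmu_t=\b_{t-1}-\sqrt{q/(QQ')}\,\g,\qquad\h_t'=\sqrt q\,\b_{t-1}+\sqrt{Q'/Q}\,\g .
\]
Put $\w^\perp=(I-\e\e^T)\w_t$ and $\w(\rho)=\w^\perp+\sqrt n\rho\,\e$. Apply the column step to the ideal matrix. Given $\cH(s_t,\gamma_{t-1})$, the result has mean $\b_{t-1}\w(\sqrt q)^T/\sqrt n$ and independent Gaussian rows with covariance
\[
I-\e\e^T-\frac{\w^\perp(\w^\perp)^T}{nQ'}+\a\a^T,\qquad\a=\sqrt{\frac{Q'}Q}\,\e-\sqrt{\frac q{nQQ'}}\,\w^\perp .
\]
Since $Q'=Q-q$, this covariance equals $I-\w(\sqrt q)\w(\sqrt q)^T/(nQ)$. So the result has law $\cL(\w(\sqrt q),\b_{t-1},Q)$ exactly. We want $\w_{t-1}=\w(\rho_t)$ in place of $\w(\sqrt q)$, where $\sqrt n\rho_t=\|\bDel_t\|+\e^T\w_t$.

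If $A$ has law $\cL(\w(\rho),\b_{t-1},Q)$, the law of $A(I-\e\e^T)$ does not depend on $\rho$. Given that matrix, and with $Q^\perp=Q-\|\w^\perp\|^2/n$,
\[
A\e=\frac\rho{Q^\perp}\Big(Q\b_{t-1}-\frac{A\w^\perp}{\sqrt n}\Big)+\sqrt{1-\frac{\rho^2}{Q^\perp}}\ \g'
\]
for a standard $\g'$. Define the new ideal matrix $A$ by changing $\rho$ from $\sqrt q$ to $\rho_t$ here, keeping $A(I-\e\e^T)$ and $\g'$. By (\ref{eq:typ}), $Q^\perp-\rho^2\geq\sigma_0^2/2$ for both values of $\rho$. Hence
\begin{equation}
E\big[\|A\e-\h_t'\|^2\,\big|\,\cH(s_t,\gamma_{t-1})\big]\leq C(\e^T\w_t)^2+C\big(\|\bDel_t\|-\sqrt{nq_t}\big)^2. \label{eq:colerr}
\end{equation}

\emph{Adding the errors.} In each step the old error is projected away from $\e$ and the new error lies along $\e$. So the squared Frobenius error grows by at most $\|A^T\e-\h_t\|^2$ or $\|A\e-\h_t'\|^2$. We check that these have expectations bounded uniformly in $t$.

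The first term of (\ref{eq:rowerr}) is the absolute value of a standard normal. Given the row copies of $\cF'_{\gamma_t}$, the vector $\e$ is fixed and the entries of $\b_t$ are independent, centered and bounded. So $E(\e^T\b_t)^2\leq C$, and likewise $E(\e^T\w_t)^2\leq C$ in (\ref{eq:colerr}). Next,
\[
E\big(\|\bDel_t\|-\sqrt{nq_t}\big)^2\leq\frac{\Var\|\bDel_t\|^2}{nq_t}\leq\frac{E\Delta_t^4}{E\Delta_t^2}.
\]
The same bound holds for $\bmu_t$, up to the negligible rounding of $\alpha n$. These ratios are finite at $t=0$. For $t\geq1$ we have $|\Delta_t|\leq4M$. By (\ref{eq:Psi}), $\mu_t$ is a bounded variable minus $B'_{\gamma_t}-B'_{\gamma_{t-1}}$, and the bounded variable vanishes when $|Z|>M$. So $E\mu_t^2\geq c_0(\gamma_t-\gamma_{t-1})$, and
\[
E\mu_t^4\leq CE\mu_t^2+C(\gamma_t-\gamma_{t-1})^2\leq CE\mu_t^2 .
\]
Summing over the $O(\log n)$ steps proves the following.

\begin{lemma}\label{lem:rebuild}
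The row and column steps use only $\bDel_t,\bmu_t,\h_t,\h_t'$ for $t\leq T$. They turn any matrix $\hat A_*\approx A_*$ into a matrix $\hat A$ with $\|\hat A-A\|_F^2=O_P(\log n)$, where $A$ has law $\cL(\x/\nu,\z,1)$ given $(\x,\z,\y)$.
\end{lemma}

\subsection{Connecting all pieces}

\begin{theorem}\label{thm:main}
Statements (AMP) and (SI) are equivalent. In particular, suppose that in one model (\ref{eq:model}) a polynomial-time algorithm improves on $E_{amp}$ by a constant, with probability not tending to zero. Then, for some quiet channel and some positive noise level, a polynomial-time algorithm finds a vector with constant correlation with $\bth$ from $O(d)$ single-index samples, with probability not tending to zero.
\end{theorem}
\begin{proof}
We first show that (SI) implies (AMP). Let an algorithm ${\cal A}$ achieve $\|\hat\x-\x\|^2\leq n(E_{amp}-\delta)$ with probability bounded below along a sequence of values of $n$. We call this event \emph{success} and work along that sequence. Take the fixed point of Lemma \ref{lem:fixed}, take $\eta\leq\delta/100$ small enough for Lemma \ref{lem:plant}, and let $d=\lfloor\iota n\rfloor$.

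\emph{Step 1: a quiet channel.} A \emph{column label} lists a type marker, $V$, $E[\tilde X|\cF_{s_*}]$ and all $\Delta_t,h_t$. With an independent standard normal $N$, pair it with
\[
Z_0=\frac{\sqrt{1-\eta}\,w/\sqrt V+\sqrt{\eta/2}\,N}{\sqrt{1-\eta/2}}\quad\mbox{if }V>0,\qquad Z_0=N\quad\mbox{if }V=0 .
\]
A \emph{row label} lists a different marker, $W$, $Y$ and all $\mu_t,h_t'$. Pair it with $Z_0$ in the same way, using $\xi/\sqrt W$. In both cases $Z_0$ has mean zero and variance one given the label. When the variance in the label is nonzero, $Z_0$ is a bounded variable plus an independent Gaussian of variance less than one. So in both cases the density of $Z_0$ is at most $C_1$ times the standard normal density, for some $C_1\geq1$.

Mix the two joint laws with weight $1/(4C_1)$ each. Add a third, constant label that carries the mass needed to make $Z_0$ standard normal. Given this label, $Z_0$ again has mean zero and variance one. The conditional law of the label given $Z_0$ is therefore a quiet channel. We use it with noise variance $\eta/2$.

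\emph{Step 2: the simulation.} Among $O(d)$ samples there are w.h.p.\ $n$ with column labels and $m$ with row labels. Assign the first such samples to the columns and rows. For the analysis only, draw the remaining variables of each column and row from their conditional law given its label and its channel input $Z_0$. This produces $\cD$, and in particular a signal $\x$.

Given $Z_0$, the label and $\bth$, the sample vector is $\cN(\sqrt{1-\eta/2}\,Z_0\bth,I-(1-\eta/2)\bth\bth^T)$. Averaging over $N$ gives (\ref{eq:samples}). Compute $\hat U$ by the first procedure of Lemma \ref{lem:plant}. A \emph{trial} on $\hat U$ consists of the following operations, with fresh randomness.
\begin{enumerate}
\item Add $\sqrt\eta\,G$ and apply the second procedure of Lemma \ref{lem:plant}.
\item Apply the steps of Lemma \ref{lem:rebuild} to obtain $\hat A$.
\item Run ${\cal A}$ on the matrix $\nu\hat A+\sqrt{1-\nu^2}\,G'$ and the labels $\y$.
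\end{enumerate}
Here $G$ and $G'$ are standard. A trial uses only $\hat U$ and the labels of the samples.

\emph{Step 3: some trial succeeds.} Let $Q_\x=\sigma^2+\|\x\|^2/n$. In (\ref{eq:model}), $\z$ is $\cN(0,Q_\x I)$ given $\x$, and the matrix has law $\cL(\x,\z/Q_\x,Q_\x)$ given $(\x,\z,\y)$. In the simulation $\z$ is standard and independent of $\x$. The divergence from the first law of $(\x,\z,\y)$ to the second is $\frac m2E(Q_\x-1-\log Q_\x)$, which is bounded because $EX^4<\infty$. By Lemma \ref{lem:basic}(iii), ${\cal A}$ still succeeds with probability bounded below if it is given the simulated $\y$ and a matrix from $\cL(\x,\z/Q_\x,Q_\x)$.

W.h.p.\ $\|\x/\nu\|^2<nQ_\x$. Such a matrix can then be written as $\nu A^\circ+\sqrt{1-\nu^2}\,G'$, where $A^\circ$ has law $\cL(\x/\nu,\z/Q_\x,Q_\x)$. So with probability bounded below, the conditional probability of success given $(A^\circ,\x,\y)$ is bounded below.

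Consider first a trial on the ideal matrix $U$ of Lemma \ref{lem:plant}. Since $Q_\x=1+O_P(n^{-1/2})$, Lemmas \ref{lem:basic}(i), \ref{lem:plant} and \ref{lem:rebuild} give a coupling with $\|\hat A-A^\circ\|_F^2=O_P(\log n)$. Apply Lemma \ref{lem:basic}(ii) to the noise $G'$. With probability bounded below, the conditional probability of success given $(\hat A,\x,\y)$ is at least $n^{-C}$. By averaging, the same holds given $(U,\cD)$, with a larger $C$.

Now apply Lemma \ref{lem:basic}(ii) to the noise $G$, using $\hat U\approx U$. With probability bounded below, a trial on $\hat U$ succeeds with conditional probability at least $n^{-C_2}$ given $(\hat U,\cD)$, for a constant $C_2$. We run $\lceil n^{C_2+1}\rceil$ trials on $\hat U$. With probability bounded below, one of them succeeds.

\emph{Step 4: from $\hat\x$ to $\hat\bth$.} The vector $\x/\nu-\w_*$ is listed in the column labels. For each trial we can thus compute $\h=\hat\x/\nu-(\x/\nu-\w_*)$. By Lemma \ref{lem:fixed}, w.h.p.\ every successful trial has
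\[
\|\h-\w_*\|^2\leq n(E_{amp}-\delta)/\nu^2\leq\|\w_*\|^2-\delta n/3 .
\]
This implies $\h\neq0$ and $\h^T\w_*\geq\|\h\|\sqrt{\delta n/3}$. Let $U_c$ have rows $\sqrt{V_i}\,\a_i$, one for each column. By (\ref{eq:samples}), w.h.p.\ $\|U_c\bth-\w_*\|^2\leq3\eta n$ and $\|U_c\|\leq4M\sqrt n$. Then $\h^TU_c\bth\geq\|\h\|\sqrt{\delta n}/3$, and the candidate $\hat\bth=U_c^T\h/\|U_c^T\h\|$ satisfies
\[
\hat\bth^T\bth\geq\epsilon_0:=\sqrt\delta/(12M).
\]

\emph{Step 5: selecting a candidate.} Given a label with $V>0$, the projection $\a^T\bth$ has tails lighter than a standard normal, so its density ratio is bounded and not constant. Hence for some $k\geq1$ the variable $\psi=E[{\rm He}_k(\a^T\bth)\,|\,\mbox{label}]$ is not identically zero, where ${\rm He}_k$ is the normalized Hermite polynomial. We append $\psi$ to the label, which keeps the channel quiet. For every unit vector $\hat\bth$, the statistic $\psi\,{\rm He}_k(\a^T\hat\bth)$ has mean $(\hat\bth^T\bth)^kE\psi^2$ and bounded variance.

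Take $d$ blocks of fresh samples, each of a large constant size, and compute the median of the block averages. It estimates this mean within $\epsilon_0^kE\psi^2/4$, except with exponentially small probability. This holds simultaneously for our polynomially many candidates. If some trial succeeded, the candidate with the largest estimate has $|\hat\bth^T\bth|\geq\epsilon_0/2$. Only boundedly many $n$ correspond to each $d$, and we pool their candidates. We have used $O(d)$ samples and polynomial time, which contradicts (SI).

\emph{The converse.} Take a quiet channel and $X\sim\cN(0,1-\sigma^2)$. For a variable with a finite fourth moment, the derivative of the minimum mean squared error at zero signal-to-noise ratio is minus the squared variance \cite{GWSV}. Applying this given $Y$ yields $e_Z(\gamma)=1-\gamma+o(\gamma)$, so $J(\gamma)=o(\gamma)$. Since $\sigma^2+e_X(s)=1-O(s)$, we get $F(s)=o(s)$. Thus $s_{amp}=0$ and $E_{amp}=1-\sigma^2$ for every $\alpha$.

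Write $\x=\sqrt n\,r\bth$ with $\|\bth\|=1$. With probability bounded below, $|r-\sqrt{1-\sigma^2}|\leq n^{-1/2}$. Given such an $r$, the divergence from the single-index law of $(\bth,A,\z)$, with $d=n$, to its law in (\ref{eq:model}) is $m(r-\sqrt{1-\sigma^2})^2/(2\sigma^2)=O(1)$. Suppose that (SI) fails for this channel with parameters $\sigma,C,\epsilon$, and take $\alpha=C$. By Lemma \ref{lem:basic}(iii), the same algorithm achieves $|\hat\bth^T\bth|\geq\epsilon$ in (\ref{eq:model}) with probability not tending to zero. Let $\hat\x=\pm\epsilon\sqrt{(1-\sigma^2)n}\,\hat\bth$, with a random sign. When the sign is right, $\|\hat\x-\x\|^2/n\leq(1-\epsilon^2)E_{amp}+o(1)$. So (AMP) fails.
\end{proof}

\section{Generic performance -- general and signed $\x$}\label{sec:generic}

We return to (\ref{eq:system}), with $\sqrt n\,\x$ having i.i.d.\ entries distributed as $X$. For the identity channel $e_Z=0$. After undoing the normalization $EX^2+\sigma^2=1$, (\ref{eq:se}) becomes
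\[
F(s)=\frac\alpha{\sigma^2+e_X(s)},
\]
and (AMP) says that $\|\hat\x-\x\|^2>E_{amp}-\delta$ w.h.p. For $\beta\in(0,1)$ define
\[
\alpha_*(\beta)=\sup\big\{E\Var(X\,|\,X+N):\ X\mbox{ bounded},\ P(X\neq0)<\beta\big\}.
\]
For signed vectors, whose entries are known to be nonnegative, define $\alpha_*^+(\beta)$ by adding the condition $X\geq0$. Every $X$ allowed here gives a $\beta n$-sparse $\x$ w.h.p.

\begin{theorem}\label{thm:generic}
Let $\sigma>0$, and let
\begin{equation}
\rho_*=\sqrt{\frac{\alpha_*(\beta)}{\alpha-\alpha_*(\beta)}}\quad\mbox{if }\alpha>\alpha_*(\beta),\qquad\rho_*=\infty\quad\mbox{otherwise}. \label{eq:rho}
\end{equation}
The supremum of $E_{amp}$ over bounded $X$ with $P(X\neq0)<\beta$ is $\rho_*^2\sigma^2$. If (SI) holds, then for every $\rho<\rho_*$ there is such an $X$ for which every polynomial-time algorithm for (\ref{eq:system}) has
\[
\|\hat\x-\x\|>\rho\sigma\quad\mbox{w.h.p.}
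\]
Both statements hold for signed vectors with $\alpha_*^+$ in place of $\alpha_*$.
\end{theorem}
\begin{proof}
The condition $0<\rho<\rho_*$ means that $\alpha\rho^2<\alpha_*(\beta)(1+\rho^2)$. Choose an allowed $X_0$ with $e_{X_0}(1)(1+\rho^2)>\alpha\rho^2$. Put $s=\alpha/(\sigma^2(1+\rho^2))$ and $X=X_0/\sqrt s$. Then $e_X(s)=e_{X_0}(1)/s>\rho^2\sigma^2$, so $F(s)<s$. Hence $s_{amp}\leq s$ and $E_{amp}>\rho^2\sigma^2$. Theorem \ref{thm:main} gives the claim about algorithms.

In the other direction, scaling shows that every allowed $X$ has $e_X(s)\leq\alpha_*(\beta)/s$. Since $s_{amp}$ is a fixed point of $F$, we get $E_{amp}\leq\alpha_*(\beta)(\sigma^2+E_{amp})/\alpha$, that is, $E_{amp}\leq\rho_*^2\sigma^2$. Scaling preserves nonnegativity, so the signed case is the same.
\end{proof}

\section{Relating the optimal error to SOCP}\label{sec:socp}

The number $\alpha_*(\beta)$ is the minimax risk of estimating a $\beta$-sparse scalar in unit Gaussian noise, and $\alpha_w(\beta)$ is the same risk when only soft thresholding is allowed \cite{DJ94,DMM09,DJM}. Formulas (\ref{eq:socp}) and (\ref{eq:rho}) thus differ only in the scalar estimator behind them.

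Donoho, Johnstone and Montanari \cite{DJM} identified $\alpha=\alpha_*(\beta)$ as the phase transition of AMP with the minimax denoiser, which does not need to know the prior. They also found that it lies slightly below $\alpha_w(\beta)$. Under (SI), Theorem \ref{thm:generic} shows that this small gain is all that polynomial time allows. For $\alpha\leq\alpha_*(\beta)$, no polynomial-time algorithm guarantees an error of $O(\sigma)$ for every $\beta n$-sparse vector.

As $\beta\to0$, both $\alpha_*(\beta)$ and $\alpha_w(\beta)$ are $(2+o(1))\beta\log(1/\beta)$ \cite{DJ94}. Let $\alpha=a\,\alpha_w(\beta)$ with $a$ fixed. If $a>1$, the SOCP error (\ref{eq:socp}) is $\sigma/\sqrt{a-1}$, and $\rho_*\sigma$ tends to the same value. If $a<1$, then $\rho_*=\infty$ for small $\beta$. So under (SI) the SOCP analyzed in \cite{Sto13} is asymptotically optimal among polynomial-time algorithms, both in its threshold and in its generic error.

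\section{Discussion}\label{sec:disc}

We have shown that the conjectured polynomial-time error of noisy compressed sensing, and of its versions with nonlinear measurements, follows from one qualitative assumption. The equivalence in Theorem \ref{thm:main} is unconditional. The lower bounds drawn from it depend on (SI), which we have not derived from a worst-case assumption or from planted clique. Theorem \ref{thm:main} shows that (SI) cannot be weakened if one wants the conjecture for all channels. A weaker assumption may suffice for the linear channel alone.

Positive noise is essential, since lattice methods beat AMP in some noiseless models \cite{SZB}. The proof also uses the Gaussian law of $A$ throughout. It would be interesting to know whether the same equivalence holds for orthogonally invariant or subsampled Fourier matrices, and whether (SI) can be reduced to a single fixed channel.

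\begin{thebibliography}{99}\small
\bibitem{BKW} A. S. Bandeira, D. Kunisky, and A. S. Wein. Computational hardness of certifying bounds on constrained PCA problems. ITCS, 2020.
\bibitem{BKMMZ} J. Barbier, F. Krzakala, N. Macris, L. Miolane, and L. Zdeborov\'a. Optimal errors and phase transitions in high-dimensional generalized linear models. \emph{PNAS}, 116, 2019.
\bibitem{BM11} M. Bayati and A. Montanari. The dynamics of message passing on dense graphs, with applications to compressed sensing. \emph{IEEE Trans. Inf. Theory}, 57, 2011.
\bibitem{BR13} Q. Berthet and P. Rigollet. Complexity theoretic lower bounds for sparse principal component detection. COLT, 2013.
\bibitem{Bol} E. Bolthausen. An iterative construction of solutions of the TAP equations for the Sherrington--Kirkpatrick model. \emph{Comm. Math. Phys.}, 325, 2014.
\bibitem{BB19} M. Brennan and G. Bresler. Optimal average-case reductions to sparse PCA: from weak assumptions to strong hardness. COLT, 2019.
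\bibitem{CRT} E. Cand\`es, J. Romberg, and T. Tao. Stable signal recovery from incomplete and inaccurate measurements. \emph{Comm. Pure Appl. Math.}, 59, 2006.
\bibitem{CM22} M. Celentano and A. Montanari. Fundamental barriers to high-dimensional regression with convex penalties. \emph{Ann. Statist.}, 50, 2022.
\bibitem{CMW} M. Celentano, A. Montanari, and Y. Wu. The estimation error of general first order methods. COLT, 2020.
\bibitem{DPLB} A. Damian, L. Pillaud-Vivien, J. D. Lee, and J. Bruna. Computational-statistical gaps in Gaussian single-index models. COLT, 2024. arXiv:2403.05529.
\bibitem{DS} J. Ding and N. Sun. Capacity lower bound for the Ising perceptron. STOC, 2019.
\bibitem{Don06} D. Donoho. High-dimensional centrally symmetric polytopes with neighborliness proportional to dimension. \emph{Discrete Comput. Geom.}, 35, 2006.
\bibitem{DJ94} D. Donoho and I. Johnstone. Minimax risk over $\ell_p$-balls for $\ell_q$-error. \emph{Probab. Theory Related Fields}, 99, 1994.
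\bibitem{DJM} D. Donoho, I. Johnstone, and A. Montanari. Accurate prediction of phase transitions in compressed sensing via a connection to minimax denoising. \emph{IEEE Trans. Inf. Theory}, 59, 2013.
\bibitem{DMM09} D. Donoho, A. Maleki, and A. Montanari. Message-passing algorithms for compressed sensing. \emph{PNAS}, 106, 2009.
\bibitem{DMM11} D. Donoho, A. Maleki, and A. Montanari. The noise-sensitivity phase transition in compressed sensing. \emph{IEEE Trans. Inf. Theory}, 57, 2011.
\bibitem{FJSW} D. Fu, C. Jones, Y. Sohn, and A. S. Wein. Degree-$o(n)$ optimality of approximate message passing. arXiv:2611.35830, 2026.
\bibitem{Gordon} Y. Gordon. On Milman's inequality and random subspaces which escape through a mesh in $\R^n$. \emph{Lecture Notes in Math.}, 1317, 1988.
\bibitem{GWSV} D. Guo, Y. Wu, S. Shamai, and S. Verd\'u. Estimation in Gaussian noise: properties of the minimum mean-square error. \emph{IEEE Trans. Inf. Theory}, 57, 2011.
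\bibitem{Huang} B. Huang. Capacity threshold for the Ising perceptron. FOCS, 2024.
\bibitem{KMSSZ} F. Krzakala, M. M\'ezard, F. Sausset, Y. Sun, and L. Zdeborov\'a. Probabilistic reconstruction in compressed sensing: algorithms, phase diagrams, and threshold achieving matrices. \emph{J. Stat. Mech.}, P08009, 2012.
\bibitem{Li26} Z. Li. Almost sharp equivalence between approximate message passing and low-degree polynomials. arXiv:2609.06988, 2026.
\bibitem{LBP} M. Lou, G. Bresler, and A. Pananjady. Efficient reductions from a Gaussian source with applications to statistical-computational tradeoffs. arXiv:2510.07250, 2025.
\bibitem{MW} A. Montanari and A. S. Wein. Equivalence of approximate message passing and low-degree polynomials in rank-one matrix estimation. arXiv:2212.06996, 2022.
\bibitem{PS} L. Pastur and M. Shcherbina. \emph{Eigenvalue Distribution of Large Random Matrices}. AMS, 2011.
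\bibitem{Ran} S. Rangan. Generalized approximate message passing for estimation with random linear mixing. ISIT, 2011.
\bibitem{RP} G. Reeves and H. Pfister. The replica-symmetric prediction for random linear estimation with Gaussian matrices is exact. \emph{IEEE Trans. Inf. Theory}, 65, 2019.
\bibitem{SZB} M. J. Song, I. Zadik, and J. Bruna. On the cryptographic hardness of learning single periodic neurons. NeurIPS, 2021.
\bibitem{Sto13} M. Stojnic. A performance analysis framework for SOCP algorithms in noisy compressed sensing. arXiv:1304.0002, 2013.
\bibitem{Tal} M. Talagrand. Transportation cost for Gaussian and other product measures. \emph{Geom. Funct. Anal.}, 6, 1996.
\bibitem{TOH} C. Thrampoulidis, S. Oymak, and B. Hassibi. Regularized linear regression: a precise analysis of the estimation error. COLT, 2015.
\end{thebibliography}

\end{document}
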